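\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Riesz transforms associated with operators of nonnegative
symbol and Fefferman's SAK principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ and $q$ be symbols of order two on $\R^n$ with $|q|\le p$. We prove
that their Weyl quantizations satisfy
$\|q^wu\|_{L^2}\le C_\eps(\|p^wu\|_{L^2}+\|u\|_{H^\eps})$ for every $\eps>0$.
This establishes in all dimensions the a priori estimate conjectured by
C.~Fefferman in 1983 as an instance of his SAK principle. More generally, if
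$L=p^w$ is subelliptic and a pseudodifferential operator $Q$ of any order is
dominated by $L^\kappa$ as a quadratic form, then $L^sQL^{-s-\kappa}$ is
bounded on $L^2$ for every real $s$. As an application, the Riesz transforms
of all orders associated with $L$ are bounded on $L^2$. Examples show that
$\eps$ cannot be zero and that $L^2$ cannot be replaced by another Lebesgue
space.
\end{abstract}

\section{Introduction}

Riesz transforms associated with Schr\"odinger operators $L=-\Delta+V$,
$V\ge0$, have been investigated since the work of Fefferman \cite{F} on the
uncertainty principle. Zhong \cite{Zhong} treated polynomial potentials and
Shen \cite{Shen} treated reverse H\"older potentials. Lu \cite{Lu} and Li
\cite{Li} carried the theory over to vector fields and nilpotent groups, and
Lin, Liu and Liu \cite{LLL} developed its endpoint on the Heisenberg group.
For the first order transforms $X_jL^{-1/2}$ the $L^2$ bound is a formal
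consequence of positivity, and the weak type $(1,1)$ is now known in great
generality (cf. \cite{CJLL,O}). For transforms of higher order, such as
$X_iX_jL^{-1}$ and $VL^{-1}$, even the $L^2$ bound is a serious matter,
because an inequality $\pm Q\le L$ between quadratic forms cannot be squared.

Fefferman \cite{F} proposed that, for smooth data, only the size of the
symbols should matter. In the formulation of H\'erau \cite{He}, the
conjecture says that
\begin{equation}\label{sak}
\|q^wu\|_{L^2}\le C_\eps\big(\|p^wu\|_{L^2}+\|u\|_{H^\eps}\big)
\end{equation}
whenever $p,q$ are symbols of order two with $|q|\le p$. It is known as the
SAK principle. H\'erau proved it in dimension one. Maniccia and Mughetti
proved it for a class of Grushin type operators in the plane \cite{MM1} and
for a class of operators with symplectic characteristic manifold \cite{MM2}.
For subelliptic differential operators, estimates of this kind come from the
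work of Rothschild and Stein \cite{RS} and of Fefferman and S\'anchez-Calle
\cite{FS}, which uses the geometry of balls in $\R^n$. As far as we know,
\eqref{sak} has remained open in every dimension $n\ge2$.

In this article we prove \eqref{sak} with no further hypothesis. We deduce it
from a stronger statement: relative to a subelliptic operator $L$ with
nonnegative symbol, a form bound for a pseudodifferential operator of any
order implies the corresponding bound on the whole Sobolev scale of $L$. Our
symbols are smooth, so the results complement the theory of rough potentials
and do not contain it.

For each energy $E$ we build a frame of wave packets $U_\nu^*g$, where $g$ is
a fixed bump function and $U_\nu$ is unitary. Near $g$, the operator
$E^{-1}U_\nu LU_\nu^*$ is a standard second order operator, and it is
subelliptic uniformly in $E$ and $\nu$. The gain is very small, but it can be
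iterated as in Kohn and Nirenberg \cite{KN}. The number of iterations is
irrelevant for a function of energy $E$. Summing over the frame, we find that
$q^w$ is almost diagonal in the dyadic spectral decomposition of $L$.

The construction owes its geometry to Fefferman and Phong \cite{FP1,FP2,F}.
Cutting phase space, straightening the symbol, averaging in one variable and
using induction on the dimension are their ideas. So is the use of an
operator estimate in lower dimension to obtain a lower bound. Rescaling to a
uniformly subelliptic operator is the method of \cite{FS} for differential
operators. The frame allows us to use this method in phase space and to sum
the local estimates without loss.

Section 2 contains the statements, and Section 3 collects estimates of
symbols. In Section 4 we construct the local models, and in Section 5 we
prove the main estimate at a fixed frequency. These two sections form one
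induction on the dimension. The theorems are proved in Section 6, which ends
with two counterexamples. Section 7 returns to Schr\"odinger operators on
stratified groups.

The letters $C,c$ stand for positive constants that may change from line to
line. They may depend on the dimension, on fixed exponents, on the number of
derivatives taken and on the constants in the hypotheses, but never on the
large parameters. We write $A\ls B$ for $A\le CB$, and $A\sim B$ for
$A\ls B\ls A$.

\section{Notations and main results}

Points of $\R^{2n}$ are written $X=(x,\xi)$, or $X=(x_1,\xi_1,X')$ with
$X'\in\R^{2n-2}$. We put $\la X\ra=(1+|X|^2)^{1/2}$ and $B(r)=B(0,r)$. The
class $S^m$ consists of the functions with
$|\partial_x^\alpha\partial_\xi^\beta a|\le
C_{\alpha\beta}\la\xi\ra^{m-|\beta|}$ on $\R^{2n}$. The Weyl quantization is
\[
a^wu(x)=(2\pi)^{-n}\iint e^{i(x-y)\cdot\xi}\,
a\Big(\frac{x+y}2,\xi\Big)u(y)\,dy\,d\xi .
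\]
We write $D=-i\partial$, and $\|\cdot\|$ is the $L^2$ norm or the operator
norm on $L^2$.

\begin{theorem}\label{thm1}
Let $p,q\in S^2$ and $|q|\le p$. For every $\eps>0$ and $s\in\R$,
\[
\|q^wu\|_{H^s}\le C\big(\|p^wu\|_{H^s}+\|u\|_{H^{s+\eps}}\big),
\qquad u\in\mathscr S(\R^n).
\]
\end{theorem}

\begin{definition}\label{def1}
An operator $L=p^w$ is called subelliptic if $0\le p\in S^2$ and there are
$c>0$ and $0<\eps\le1$ such that $\la Lu,u\ra\ge c\|u\|_{H^\eps}^2$ for all
$u\in\mathscr S(\R^n)$.
\end{definition}

Such an operator is essentially self-adjoint (Lemma \ref{lem8}), so its
powers are defined. Every nonnegative $p\in S^2$ gives a subelliptic operator
after the addition of $C\la\xi\ra^{2\eps}$.

\begin{theorem}\label{thm2}
Let $L$ be subelliptic, $\kappa\ge0$, and $q\in S^m$ for some $m$. If
$L^{-\kappa/2}q^wL^{-\kappa/2}$ is bounded on $L^2$, then
$L^sq^wL^{-s-\kappa}$ is bounded on $L^2$ for every $s\in\R$.
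\end{theorem}

For real $q$ the converse follows by duality and interpolation. Thus, for
real symbols of any order, $q^wL^{-\kappa}$ is bounded if and only if
$\pm q^w\le CL^\kappa$.

\begin{theorem}\label{thm3}
Let $L=p^w$ be subelliptic.
\begin{itemize}
\item[\rm(i)] If $f_1,\dots,f_k\in S^1$ and $|f_j|^2\le Cp$, then the Riesz
transform $f_1^w\cdots f_k^wL^{-k/2}$ is bounded on $L^2$.
\item[\rm(ii)] If $L_1=p_1^w$ is subelliptic and $p_1\le Cp$, then
$L_1^sL^{-s}$ is bounded on $L^2$ for every $s\ge0$.
\end{itemize}
\end{theorem}

In particular, comparable symbols define the same Sobolev spaces of all
orders. All three theorems are proved in Section 6.

\section{Estimates of the symbols}

For $A>0$ and $r,N\ge1$ we write
\begin{align*}
f\in AS_r&\quad\text{if}\quad
|\partial^\alpha f|\le C_\alpha Ar^{-|\alpha|},\\
f\in A\Sigma_N&\quad\text{if}\quad
|\partial_x^\alpha\partial_\xi^\beta f|\le C_{\alpha\beta}AN^{-|\beta|},
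\end{align*}
with constants independent of the parameters. An affine symplectic change of
variables in a Weyl symbol is implemented by a unitary conjugation. In
particular, a dilation turns $N^2\Sigma_N$ into $r^4S_r$ with $r=\sqrt N$.

We use the Weyl calculus \cite[Sections 18.4--18.6]{H}, also for symbols
valued in Hilbert spaces or in operators between them. Symbols with bounded
derivatives give bounded operators. Successive terms of the composition
formula gain $r^{-2}$ in $S_r$ and $N^{-1}$ in $\Sigma_N$. We put
$\|h\|_K=\|(1+|x|^2+|D|^2)^{K/2}h\|$. If all derivatives of $f$ are
$O(\la X\ra^K)$, then $\|f^wh\|_k\ls\|h\|_{k+K}$ for every $k$.

\begin{lemma}[Fefferman and Phong {\cite{FP1}, \cite[Theorem 18.6.8]{H}}]
\label{lem1}
If $a\ge0$ belongs to $S^2$, to $r^4S_r$ or to $N^2\Sigma_N$, then
$a^w\ge-C$.
\end{lemma}

A canonical transformation $\Phi$ is called admissible at scale $r$ if it is
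composed of translations, symplectic rotations, and the time one flow of a
real Hamiltonian $h_t\in r^2S_r$, $0\le t\le1$, supported in $B(Cr)$. The
next lemma is Egorov's theorem for the Weyl quantization, with semiclassical
parameter $r^{-2}$ (cf. \cite{BR} and \cite[Chapter 11]{Z}). Only even powers
of that parameter occur, because the expansion of a commutator has only odd
terms.

\begin{lemma}\label{lem2}
If $\Phi$ is admissible at scale $r$, there is a unitary $V$ such that
$Vf^wV^*=\widetilde f^{\,w}$ for $f\in S_r$, where for every $J$
\[
\widetilde f-\sum_{j<J}r^{-4j}(D_jf)\circ\Phi\in r^{-4J}S_r .
\]
Here $D_0=1$, and the $D_j$ are polynomials in $r\partial$ with coefficients
in $S_r$.
\end{lemma}

We denote by $b_J$ the mean of a function $b$ over an interval $J$.

\begin{lemma}\label{lem3}
Let $K\ge1$ be a fixed integer.
\begin{itemize}
\item[\rm(i)] On a fixed ball or rectangle, the derivatives of $f$ of order
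at most $K$ are bounded by
$C\sup|f|+C\max_{|\beta|=K}\sup|\partial^\beta f|$.
\item[\rm(ii)] If $b\ge0$ and $|b^{(K)}|\le C$ on $[-1,1]$, and
$J\subset[-1,1]$ is an interval, then
$\sup_Jb\ls b_J+1$ and $|J|^K\,b_{[-1,1]}\ls b_J+1$.
\item[\rm(iii)] If $A,\sigma\ge1$, $f\in\sigma^KS_\sigma$ and
$|\partial^\alpha f(0)|\ls A$ for $|\alpha|<K$, then
$|\partial^\alpha f(X)|\ls A\la X\ra^K$ for all $\alpha$ and $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Subtract a Taylor polynomial $T$ of degree $K-1$. This gives (iii) at once,
and (i) follows from the equivalence of norms on polynomials. For (ii) use
$|b-T|\le C$ and $|J|^K\sup_{[-1,1]}|T|\ls\sup_J|T|\ls|T|_J$.
\end{proof}

We need the Fefferman--Phong decomposition in the following form.

\begin{lemma}\label{lem4}
Let $0\le a\in\rho^4S_\rho$, and let $H$ be large with $H\ls\rho^4$. There
are at most $C\rho^{2n}$ balls $B_\iota$, with numbers $r_\iota$, real
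functions $\chi_\iota\in S_{r_\iota}$ and transformations $\Phi_\iota$
admissible at scale $r_\iota$, such that:
\begin{itemize}
\item[\rm(i)] $H\ls r_\iota^4\ls\rho^4$, the radius of $B_\iota$ is
$\sim r_\iota$, and $a\ls r_\iota^4$ on $B_\iota$. The doubled balls
$2B_\iota$ lie in $B(3\rho)$ and have bounded overlap.
\item[\rm(ii)] $\sum\chi_\iota^2\ge1$ on $B(2\rho)$,
$\operatorname{supp}\chi_\iota\subset\Phi_\iota(B(r_\iota/2))$, and
$\Phi_\iota(B(10r_\iota))\subset B_\iota$.
\item[\rm(iii)] On $B(10r_\iota)$, either
$a\circ\Phi_\iota+H\sim r_\iota^4$, or
\begin{equation}\label{nf}
a\circ\Phi_\iota=e(X)\,\xi_1^2+b(x_1,X'),\qquad
e\sim r_\iota^2,\quad 0\le b\in r_\iota^4S_{r_\iota}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Put $d(X)=(H+a(X)+|a''(X)|^2)^{1/4}\ls\rho$. The fourth derivatives of $a$
are bounded and $a\ge0$. So the odd part of the cubic Taylor polynomial at
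$X$ is $O(d(X)^4)$ on $B(X,d(X))$. Hence
$|\partial^\alpha a|\ls d(X)^{4-|\alpha|}$ on that ball. On
$B(X,c_0d(X))$ we then have $\frac12\le d/d(X)\le2$ and, by positivity,
$|\nabla a|\ls d\sqrt a$.

Let $\tau>0$ be small. Choose a maximal family of disjoint balls
$B(X_\iota,\tau d_\iota/8)$, where $X_\iota\in B(2\rho)$ and
$d_\iota=d(X_\iota)$. The balls $B(X_\iota,\tau d_\iota/2)$ cover $B(2\rho)$.
Let $\chi_\iota$ equal one on such a ball and be supported in its double. Fix
$\iota$, write $d=d_\iota$, and let $A$ be a large constant independent of
$\tau$.

If $a(X_\iota)+H\ge A^2\tau^2d^4$, then $a+H\ge\tau^2d^4$ on
$B(X_\iota,20\tau d)$. We take $r_\iota=2\tau d$ and let $\Phi_\iota$ be the
translation by $X_\iota$.

Otherwise $|a''(X_\iota)|\ge d^2/2$ and $|\nabla a(X_\iota)|\ls A\tau d^3$.
The even part of Taylor's formula gives
$a''(X_\iota)\ge-C\sqrt{a(X_\iota)}$. So $a''(X_\iota)$ has an eigenvalue
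$\sim d^2$ when $\tau$ is small. After a symplectic rotation,
$\partial_{\xi_1}^2a\sim d^2$ on $B(X_\iota,c_1d)$. There is a zero of
$\partial_{\xi_1}a$ within distance $CA\tau d$ of $X_\iota$, and we move it
to the origin. By the implicit function theorem and Taylor's formula,
\[
a=e_0(X)\big(\xi_1-\lambda(x_1,X')\big)^2+b_0(x_1,X')
\quad\text{on }B(c_2d),
\]
where $e_0\sim d^2$, $b_0\ge0$, $\lambda\in dS_d$ and $\lambda(0)=0$. Consider
the Hamiltonian $-x_1\lambda(tx_1,X')$, cut off outside $B(d)$. Its flow
fixes the origin. On $B(c_3d)$ the flow preserves $x_1$, moves $X'$
independently of $\xi_1$, and satisfies
$\dot\xi_1=\frac d{dt}\big(t\lambda(tx_1,X'(t))\big)$. Thus its time one map
puts $a$ in the form \eqref{nf} on $B(c_3d)$. We extend $b$ by means of a
cutoff. The constants $c_j$ and the Lipschitz constants of
$\Phi_\iota^{\pm1}$ do not depend on $\tau$. We may therefore take
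$r_\iota=C_1\tau d$ with $C_1$ large.

In both cases let $B_\iota=B(X_\iota,C_2\tau d)$ with $C_2$ large, and
finally fix $\tau$ small. The bounded overlap follows from the slow variation
of $d$.
\end{proof}

The last lemma of this section is an uncertainty principle for operator
valued potentials. Its main hypothesis is a reverse H\"older condition of the
kind considered for matrices in \cite{DI}. Put
$m_N(\xi)=N^2\xi^2/(N^2+\xi^2)$.

\begin{lemma}\label{lem5}
Let $W(y)\ge0$, $|y|\le1$, be a continuous family of bounded operators on a
Hilbert space $\mathcal H$. Divide $[-1,1]$ into intervals $J$ of length
$s\ge c/N$. Suppose that $W_J\ge\Lambda>0$ and $\|W(y)W_J^{-1}\|\le C$ for
$y\in J$. Then, for $v\in L^2(\R;\mathcal H)$ and $\eta\in\R$,
\[
\int_{-1}^1\|v(y)\|^2dy\ls\Lambda^{-1}\int_{-1}^1\la W(y)v(y),v(y)\ra\,dy
+s^2\la m_N(D+\eta)v,v\ra .
\]
\end{lemma}

\begin{proof}
Multiplying $v$ by $e^{i\eta y}$, we may assume $\eta=0$. For $y\in J$,
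\[
v(y)=\frac1s\int_JW_J^{-1}W(z)v(z)\,dz
+\frac1s\int_JW_J^{-1}W(z)\big(v(y)-v(z)\big)\,dz .
\]
We have $\|W_J^{-1}W(z)\|\le C$ and
$\|W_J^{-1}W(z)^{1/2}\|^2=\|W_J^{-1}W(z)W_J^{-1}\|\le C/\Lambda$. Square,
integrate in $y$ and sum over $J$. The first term gives the first term of
the assertion. The second is at most
$C\sup_{|t|\le s}\|v(\cdot+t)-v\|^2$, and
$|e^{it\xi}-1|^2\ls s^2m_N(\xi)$ for $|t|\le s$.
\end{proof}

\section{Local models}

The following is Theorem \ref{thm2} at a fixed frequency.

\begin{proposition}\label{pro1}
Fix $\eps>0$, $\kappa\ge0$ and $m$. Let $R\ge1$, $0\le p\in R^4S_R$ and
$L=p^w\ge R^\eps$. Let $q\in R^mS_R$ be $O(R^{-\infty})$, with all its
derivatives, outside $B(CR)$. If $\|L^{-\kappa/2}q^wL^{-\kappa/2}\|\le C$,
then $\|L^sq^wL^{-s-\kappa}\|\le C_s$ for every $s\in\R$.
\end{proposition}

From now on $E$ is a sufficiently large parameter and $\sigma=E^{1/4}$. Fix a
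real $g_1\in C_c^\infty(-\frac12,\frac12)$ with
$\sum_{k\in\mathbb Z}g_1(x-k/2)^2=1$. In any dimension, $g$ denotes the
tensor power of $g_1$. Fix also an even $\omega\in C_c^\infty(-1,1)$,
nonincreasing on $[0,1]$ and equal to one on $[-\frac34,\frac34]$.

\begin{proposition}\label{pro2}
Let $E\le H\ls\rho^4$, $\rho\le E^C$ and $0\le a\in\rho^4S_\rho$. There are
constants $\theta,\delta\in(0,\frac12]$ and $K$, at most $E^C$ unitary
operators $U_\nu$, and numbers $H_\nu=EN_\nu^2$ with
$H\le H_\nu\ls\rho^4$, having the properties below. We denote by $f_\nu$ the
Weyl symbol of $U_\nu f^wU_\nu^*$ and put
\begin{gather*}
Q_\nu=[-1,1]^n\times[-\theta N_\nu,\theta N_\nu]^n,\qquad
\omega_\nu=\prod_{j=1}^n\omega(x_j)\,
\omega\Big(\frac{\xi_j}{\theta N_\nu}\Big),\\
f_\nu^\sharp=E^{-1}\omega_\nu f_\nu+(1-\omega_\nu)N_\nu^2 .
\end{gather*}
\begin{itemize}
\item[\rm(a)] If $f\in S_\rho$, then $f_\nu\in S_\sigma$.
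\item[\rm(b)] Let $f\in E^MS_\rho$ for some fixed $M$. Suppose that
$|\partial^\alpha f|\ls\rho^{4-|\alpha|}$ for all $\alpha$ and
$|f|\ls a+H_\nu$ on $B(3\rho)$. Then
\[
|\partial_x^\alpha\partial_\xi^\beta f_\nu|\ls H_\nu N_\nu^{-|\beta|}
\quad\text{on }Q_\nu .
\]
If moreover $f$ is real and $f\ge0$ on $B(3\rho)$, then $f_\nu\ge-C$ on
$Q_\nu$.
\item[\rm(c)] If $H_\nu>H$, then $(a_\nu^\sharp)^w\ge cN_\nu^\delta-C$.
\item[\rm(d)] If $\phi\in S_\rho$ is supported in $B(\rho)$, then
\[
\|\phi^wu\|^2\ls\sum_\nu|\la U_\nu u,g\ra|^2+O(E^{-\infty})\|u\|^2 .
\]
\item[\rm(e)] $\sum_\nu\|U_\nu u\|_{-K}^2\ls\|u\|^2$.
\end{itemize}
\end{proposition}

We prove the two propositions together by induction on $n$. For $n=0$,
symbols and operators are numbers. Proposition \ref{pro1} is then trivial,
and Proposition \ref{pro2} holds with a single index and $H_\nu=\max(H,a)$.
In this section we assume both propositions in dimension $n-1$ and prove
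Proposition \ref{pro2} in dimension $n$. Section 5 deduces Proposition
\ref{pro1} in dimension $n$.

For $\ell\ge1$ and $Y\in\R^{2k}$, let $T_Y$ be a unitary operator on
$L^2(\R^k)$ such that $T_Yf^wT_Y^*$ has the symbol
$f(Y+(\ell x,\xi/\ell))$. The point $Y$ will always belong to the lattice
$(\frac\ell2\mathbb Z)^k\times(\frac{2\pi}\ell\mathbb Z)^k$. For a function
$v$ on $\R^k$ with values in a Hilbert space, $\la v,h\ra$ is the vector
$\int v\bar h$.

\begin{lemma}\label{lem6}
For some $K$ we have $\sum_Y\|\la T_Yv,h\ra\|^2\ls\|h\|_K^2\|v\|^2$. If
$\sigma\ell\ls r\le E^C$ and $\phi\in S_r$ is supported in $B(r)$, then
\[
\|\phi^wv\|^2\ls\sum_{|Y|\le2r}\|\la T_Yv,g\ra\|^2+O(E^{-\infty})\|v\|^2 .
\]
\end{lemma}

\begin{proof}
For the first assertion, cut $h$ into pieces supported in unit cubes and use
Parseval's identity for Fourier series. The same identity shows that the
functions $T_Y^*g$ form a Parseval frame, so
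$v=\sum_YT_Y^*g\otimes\la T_Yv,g\ra$. The terms with $|Y|\le2r$ give the main
term. If $|Y|>2r$, the symbol of $T_Y\phi^wT_Y^*$ has bounded derivatives and
vanishes on $B(|Y|/2\ell)$. Hence $\|\phi^wT_Y^*g\|\le C_M(|Y|/\ell)^{-M}$
for every $M$. The sum of these norms is $O(E^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro2}]
Apply Lemma \ref{lem4}. Fix $\iota$, write $r,\Phi$ for $r_\iota,\Phi_\iota$,
and let $V$ be given by Lemma \ref{lem2}. Put $\ell=\max(1,r/\sqrt E)$. Since
$r\gtrsim\sigma$, we have $\sigma\ell\ls r$.

\emph{Case I: $r^2\le E$, or the first alternative of Lemma
\ref{lem4}(iii) holds.} For each lattice point $Y\in\R^{2n}$ with $|Y|\le2r$
put
\[
\nu=(\iota,Y),\qquad U_\nu=T_YV,\qquad H_\nu=\max\big(H,a(\Phi Y)\big).
\]

\emph{Case II: the remaining case.} Now $\ell=r/\sqrt E$ and \eqref{nf}
holds. For each lattice point $Y=(y_0,\zeta_0)\in\R^2$ with $|Y|\le2r$ put
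\[
\eta=\ell\zeta_0,\qquad b_y=b(y_0+\ell y,\cdot),\qquad
a'=b_{[-1,1]},\qquad H'=\max(H,E\eta^2),
\]
where $b_J$ is the mean of $b_y$ over $y\in J$. Note that $H'\ls r^4$. Apply
Proposition \ref{pro2} in dimension $n-1$ to $a'$, with $r,H'$ in place of
$\rho,H$. This gives operators $U_{\nu'}$, numbers $H_{\nu'}$, and constants
$\theta',\delta'$ independent of $\iota$ and $Y$. Put
\[
\nu=(\iota,Y,\nu'),\qquad U_\nu=(T_Y\otimes U_{\nu'})V,\qquad
H_\nu=H_{\nu'} .
\]
Conjugation by $1\otimes U_{\nu'}$ acts on symbols by the continuous linear
map $f\mapsto f_{\nu'}$, with $(x_1,\xi_1)$ as parameters. Fix an integer
$K_0\ge2$ with $\rho^4\le E^{K_0/2}$. Then $|\partial_y^{K_0}b_y|\le C$, so
Lemma \ref{lem3}(ii) gives
\begin{equation}\label{rh}
0\le b_y\ls b_J+1\quad(y\in J),\qquad |J|^{K_0}a'\ls b_J+1
\end{equation}
for all intervals $J\subset[-1,1]$.

There are at most $E^C$ indices, and $H\le H_\nu\ls r^4$ in both cases. We
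write $N=N_\nu$. Since $N/\ell\le\sqrt{H_\nu}/r\ls r$, we can choose
$\theta\le\theta'$ so small that $\sqrt n\,(\ell+\theta N/\ell)\le r$.
Property (a) follows from Lemma \ref{lem2}, the inequality $\sigma\ell\ls r$
and (a) in dimension $n-1$. It holds even for $f\in S_r$.

\smallskip
\emph{Proof of} (b). We shall use only that
\begin{equation}\label{ad}
f\in E^MS_r,\qquad\text{and}\qquad
|\partial^\alpha f|\ls r^{4-|\alpha|},\quad|f|\ls a+H_\nu
\quad\text{on }B_\iota .
\end{equation}
This follows from the hypotheses by Lemma \ref{lem3}(i), since
$a+H_\nu\ls r^4$ on $B_\iota$ and $\rho^{4-k}\ls r^{4-k}$ for $k\ge4$. Lemma
\ref{lem2}, with $J$ large, gives $\widetilde f\in E^MS_r$ and
\begin{equation}\label{eg}
|\partial^\alpha\widetilde f|\ls r^{4-|\alpha|},\qquad
\widetilde f=f\circ\Phi+O(1)\qquad\text{on }B(10r).
\end{equation}

In Case I we have $r\ell\ls\sqrt E+\sqrt{H_\nu/E}$ and
$rN/\ell\le\sqrt{H_\nu}$. The function $\sqrt{a\circ\Phi}$ has Lipschitz
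constant $Cr$ on $B(3r)$. Therefore, if $\theta$ is small and $E$ is large,
\begin{equation}\label{flat}
\big|\sqrt{a\circ\Phi(Y+(\ell x,\xi/\ell))}-\sqrt{a\circ\Phi(Y)}\big|
\le\tfrac14\sqrt{H_\nu}+C\sqrt E\qquad\text{on }Q_\nu .
\end{equation}
Thus $|f_\nu|\ls H_\nu$ on $Q_\nu$. In the variables $(x,\xi/N)$, its
derivatives of order $k\ge2$ are at most
$Cr^4(\sqrt{H_\nu}/r^2)^k\ls H_\nu$. Lemma \ref{lem3}(i) and \eqref{eg} give
(b).

In Case II consider
\[
F(y,z,X')=\widetilde f(y_0+\ell y,\zeta_0+Nz/\ell,X'),\qquad
|y|\le1,\ |z|\le\theta .
\]
For $|X'|\le3r$, we get $|F|\ls a'+H_\nu$ from \eqref{nf}, \eqref{rh} and
\eqref{eg}. Moreover,
\[
|\partial_y^j\partial_z^kF|\ls r^4E^{-j/2}\big(\sqrt{H_\nu}/r^2\big)^k
\ls H_\nu\qquad\text{if }j\ge K_0\text{ or }k\ge2 .
\]
By Lemma \ref{lem3}(i), $|\partial_y^j\partial_z^kF|\ls a'+H_\nu$ for all
$j,k$. So each $\partial_y^j\partial_z^kF(y,z,\cdot)$ satisfies the
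hypotheses of (b) in dimension $n-1$, and the estimates of $f_\nu$ follow. If
$f\ge0$ on $B_\iota$, then $F+C\ge0$ for $|X'|\le3r$. The lower bound then
follows by induction too.

\smallskip
\emph{Proof of} (c). By (b), $a_\nu^\sharp\in N^2\Sigma_N$. We may assume
that $N$ is large, since otherwise $(a_\nu^\sharp)^w$ is bounded. In Case I,
$a(\Phi Y)=H_\nu$. By \eqref{eg} and \eqref{flat},
$a_\nu^\sharp\ge N^2/4-C$, and Lemma \ref{lem1} applies.

In Case II, by (b) in dimension $n-1$, the map $f\mapsto f_{\nu'}$ preserves
inequalities on $Q_{\nu'}$ up to an additive constant, for all the symbols
under consideration. Hence \eqref{nf} and \eqref{eg} give
\begin{equation}\label{low}
a_\nu\ge cE(\xi_1+\eta)^2+(b_{x_1})_{\nu'}-C,\qquad
(b_{x_1})_{\nu'}\ge-C\qquad\text{on }Q_\nu .
\end{equation}
If $H_\nu=H'>H$, then $|\eta|=N$. In that event
$a_\nu^\sharp\ge cN^2-C$, and Lemma \ref{lem1} applies again.

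Suppose that $H_\nu>H'$. Put $\beta_y=(b_y)_{\nu'}^\sharp$, and let $\beta_J$
be its mean over $J$. These symbols and the $y$-derivatives of $\beta_y$
belong to $N^2\Sigma_N$. From \eqref{rh} we get
\begin{equation}\label{rh2}
-C\le\beta_y\le C\beta_J+C\quad(y\in J),\qquad
|J|^{K_0}\beta_{[-1,1]}\le C\beta_J+C .
\end{equation}
By (c) in dimension $n-1$, $\beta_{[-1,1]}^w\ge cN^{\delta'}-C$. Let
$W(y)=(\beta_y+C_0)^w$, with $C_0$ so large that both the symbol and the
operator are nonnegative. Divide $[-1,1]$ into intervals $J$ of length
$s\sim N^{-\delta'/(2K_0)}$. Lemma \ref{lem1} and \eqref{rh2} give
\[
W_J\ge cN^{\delta'/2},\qquad 0\le W(y)\le CW_J\quad(y\in J).
\]
The symbol $\beta_y-\beta_J$ is supported in $Q_{\nu'}$. After a dilation we
may apply Proposition \ref{pro1} in dimension $n-1$, with $R=\sqrt N$,
$L=W_J$, $q=\beta_y-\beta_J$ and $\kappa=1$. We obtain
$\|W(y)W_J^{-1}\|\le C$ for $y\in J$, which is the hypothesis of Lemma
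\ref{lem5}.

Now consider the symbol
\[
G=m_N(\xi_1+\eta)+\omega(x_1)\beta_{x_1}+(1-\omega(x_1))N^2\in N^2\Sigma_N .
\]
Since $\|W(y)\|\ls N^2$, the operator $G^w+C_0$ dominates a positive multiple
of
\[
m_N(D_1+\eta)+\mathbf 1_{|x_1|\le1}W(x_1)+\mathbf 1_{|x_1|>1}N^2 .
\]
Lemma \ref{lem5} yields $G^w+C_0\ge cN^{\delta'/K_0}$. By \eqref{low} and
$\omega_\nu\le\omega(x_1)\omega_{\nu'}$,
\[
G\le CE^{-1}a_\nu+(1-\omega_\nu)N^2+C\quad\text{on }Q_\nu .
\]
Writing $G=\omega_\nu G+(1-\omega_\nu)G$, we get $G\le Ca_\nu^\sharp+C$
everywhere. Lemma \ref{lem1} proves (c) with $\delta=\delta'/K_0$.

\smallskip
\emph{Proof of} (d). The family $(\chi_\iota)$ is an $\ell^2$-valued symbol
in $S_\sigma$, elliptic on $B(2\rho)$. The usual parametrix construction
gives
\[
\|\phi^wu\|^2\ls\sum_\iota\|\chi_\iota^wu\|^2+O(E^{-\infty})\|u\|^2 .
\]
By Lemma \ref{lem2}, $\widetilde\chi_\iota$ and its derivatives are
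$O(E^{-\infty})$ outside $B(r/2)$. So
$\|\chi_\iota^wu\|\ls\|\phi_0^wVu\|+O(E^{-\infty})\|u\|$ whenever
$\phi_0\in S_r$ equals one on $B(3r/4)$. In Case I take $\phi_0$ supported in
$B(r)$ and use Lemma \ref{lem6}. In Case II take
$\phi_0=\phi_1(x_1,\xi_1)\phi'(X')$, with both factors supported in balls
$B(r)$. Use Lemma \ref{lem6} in the first variable, and then (d) in dimension
$n-1$ for the functions $\la T_YVu,g_1\ra$. The sum of the errors is
$O(E^{-\infty})\|u\|^2$, because there are at most $E^C$ of them.

\smallskip
\emph{Proof of} (e). It is enough to find $K$ such that
\begin{equation}\label{bes}
\sum_\nu|\la U_\nu u,h\ra|^2\ls\|h\|_K^2\|u\|^2
\end{equation}
for all Hermite functions $h$. Indeed, summation over $h$ then gives (e) with
a larger $K$. If the sum is restricted to one $\iota$, then \eqref{bes}
follows from Lemma \ref{lem6} and, in Case II, from (e) in dimension $n-1$,
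since $h$ is a tensor product.

Let $\psi_\iota\in S_{r_\iota}$ be real, equal to one on $B_\iota$ and
supported in $2B_\iota$. We apply the restricted estimate to $\psi_\iota^wu$
and use $\sum\|\psi_\iota^wu\|^2\ls\|u\|^2$, which follows from the bounded
overlap. It remains to treat $(1-\psi_\iota^w)u$. For any fixed $M$, the
symbol $f=E^M(1-\psi_\iota)$ satisfies \eqref{ad}. Hence
$|\partial^\alpha f_\nu(0)|\ls H_\nu$ and $f_\nu\in E^MS_\sigma$. Lemma
\ref{lem3}(iii) gives, for some $K=K(M)$,
\[
|\la U_\nu(1-\psi_\iota^w)u,h\ra|=E^{-M}|\la U_\nu u,f_\nu^wh\ra|
\ls E^{-M}\rho^4\|h\|_K\|u\| .
\]
We choose $M$ large and sum over $\nu$. This proves \eqref{bes}.
\end{proof}

\section{Proof of the estimate at a fixed frequency}

Let $N\ge1$ be a parameter. A symbol $f$ is called tame if, for some fixed
$C$ and $0<\gamma\le1$,
\[
|\partial^\alpha f(X)|\le C_\alpha N^{C-\gamma|\alpha|}\la X/N\ra^C .
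\]
Operators with tame symbols form an algebra. We call an operator residual if
all Schwartz seminorms of its symbol are $O(N^{-\infty})$. Tame symbols and
the class $\Sigma_N$ both belong to the calculus of the metric
$|dx|^2+N^{-2\gamma}|d\xi|^2$, whose gain is $N^{-\gamma}$. Consequently, if
$\phi\in C_c^\infty$ is fixed and a symbol of either kind vanishes near the
support of $\phi(x,\xi/N)$, the product of the two operators is residual.
This remains true if other factors of either kind are inserted between them.

\begin{lemma}\label{lem7}
Let $A$ have a real tame symbol and let $A_0$ have a real symbol in
$N^2\Sigma_N$. Suppose that the two symbols agree on
\[
\Omega=[-\tfrac34,\tfrac34]^n\times[-\tfrac34\theta N,\tfrac34\theta N]^n
\]
and that $A_0\ge cN^\delta-C$. If $F$ has a tame symbol, then for every $K>0$
there is $J$ such that
\[
|\la Fv,g\ra|\ls\sum_{i\le J}\|A^iv\|_{-K},\qquad v\in L^2 .
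\]
\end{lemma}

\begin{proof}
For bounded $N$, the function $F^*g$ lies in a bounded subset of
$\mathscr S$, and the assertion is clear. We may thus assume
$A_0\ge cN^\delta$, with a smaller $c$. Let $Z_0,\dots,Z_J$ have real symbols
$\phi_j(x,\xi/N)$ supported in the interior of $\Omega$. We choose them so
that $\phi_0=1$ near $[-\frac12,\frac12]^n\times\{0\}$ and $\phi_{j+1}=1$
near $\operatorname{supp}\phi_j$.

The function $g$ is supported in $[-\frac12,\frac12]^n$ and its Fourier
transform decreases rapidly. So $(1-Z_0)g$ is $O(N^{-\infty})$ in
$\mathscr S$, and the same is true of $(1-Z_1)F^*g$. Therefore
\begin{equation}\label{k1}
|\la Fv,g\ra|\ls N^{C_1}\|Z_1v\|+\|v\|_{-K},
\end{equation}
where $C_1$ does not depend on $J$. Next we use the identity
\[
\la A_0Z_jv,Z_jv\ra=\operatorname{Re}\la Z_jA_0v,Z_jv\ra
-\tfrac12\la[Z_j,[Z_j,A_0]]v,v\ra .
\]
The double commutator $T$ has a symbol in $\Sigma_N$, so it is bounded. The
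operators $T-Z_{j+1}TZ_{j+1}$ and $Z_jA_0-Z_jZ_{j+1}A$ are residual. It
follows that
\[
\|Z_jv\|\ls N^{-\delta/2}\big(\|Z_{j+1}Av\|+\|Z_{j+1}v\|\big)
+O(N^{-\infty})\|v\|_{-K}.
\]
The same holds with $A^iv$ in place of $v$, since $Z_j$ maps $\mathscr S'$
into $\mathscr S$. Iterate this inequality, and end with
$\|Z_Jw\|\ls N^K\|w\|_{-K}$. We obtain
\[
\|Z_1v\|\ls N^{K-(J-1)\delta/2}\sum_{i\le J}\|A^iv\|_{-K}.
\]
In view of \eqref{k1}, it suffices to take $(J-1)\delta/2\ge K+C_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro1}]
Since $R^\eps\le L\le CR^4$, we may assume that $R$ is large. Fix $E$ with
$R^\eps/2\le E\le CR^4$. Apply Proposition \ref{pro2} with $a=p$, $H=E$, and
$\rho$ a large constant multiple of $R$.

We claim that $E^{-1}p_\nu$ and $E^{-\kappa}q_\nu$ are tame with respect to
$N=N_\nu$, uniformly in $\nu$ and $E$. By (a), both $p_\nu$ and $q_\nu$
belong to $\sigma^{K_1}S_\sigma$ for a fixed integer $K_1$. By (b) and Lemma
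\ref{lem3}(iii),
\begin{equation}\label{pg}
|\partial^\alpha p_\nu(X)|\ls H_\nu\la X\ra^{K_1}.
\end{equation}
Hence $\|(p_\nu^w)^th\|\ls H_\nu^t$ for each fixed $h\in\mathscr S$. This
holds first for integers $t\ge0$, and then for all $t\ge0$ by interpolation.
The form bound for $q^w$ now gives
\[
|\la q_\nu^wh,h'\ra|\ls H_\nu^\kappa\qquad\text{for fixed }h,h'\in\mathscr S .
\]
Let $T$ be the Taylor polynomial of $q_\nu$ of degree $K_1-1$ at the origin.
All derivatives of $q_\nu-T$ are $O(\la X\ra^{K_1})$, so
$|\la T^wh,h'\ra|\ls H_\nu^\kappa$ as well. Finitely many of the functionals
$T\mapsto\la T^wh,h'\ra$ separate the polynomials of this degree. Thus the
coefficients of $T$ are $O(H_\nu^\kappa)$, and Lemma \ref{lem3}(iii) gives
\begin{equation}\label{qg}
|\partial^\alpha q_\nu(X)|\ls H_\nu^\kappa\la X\ra^{K_1}.
\end{equation}
Since $N\le E^C$, we can fix $\gamma>0$ with $N^\gamma\le\sigma^{1/2}$. For
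$|\alpha|<2K_1$ the tame estimates follow from \eqref{pg} and \eqref{qg}. For
$|\alpha|\ge2K_1$ they follow from
$\sigma^{K_1-|\alpha|}\le N^{-\gamma|\alpha|}$. The claim is proved.

Fix an integer $j\ge0$ and put $F=E^{-j-\kappa}L^jq^w$. Then $U_\nu FU_\nu^*$
has a tame symbol. Lemma \ref{lem7} applies with $A=E^{-1}p_\nu^w$ and
$A_0=(p_\nu^\sharp)^w$. Indeed, the lower bound for $A_0$ is (c) if
$N_\nu>1$, and is trivial if $N_\nu=1$. Choose $\phi$ as in (d), equal to one
on $B(\rho/2)$. Then $\|(1-\phi^w)F\|=O(E^{-\infty})$. Using (d), Lemma
\ref{lem7} and (e) in turn, we get
\begin{align*}
\|Fu\|^2&\ls\sum_\nu|\la U_\nu Fu,g\ra|^2+\|u\|^2\\
&\ls\sum_{i\le J}\sum_\nu\|U_\nu(L/E)^iu\|_{-K}^2+\|u\|^2
\ls\sum_{i\le J}\|(L/E)^iu\|^2 .
\end{align*}

Let $\Pi_k$ be the spectral projection of $L$ for $[2^k,2^{k+1})$. Taking
$E=2^k$, we find $\|L^jq^w\Pi_k\|\ls2^{k(j+\kappa)}$. The same holds for the
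adjoint $\bar q^{\,w}$. Therefore
\[
\|\Pi_lq^w\Pi_k\|\le C_j\,2^{\kappa\min(k,l)}\,2^{-j|k-l|}
\qquad\text{for every }j .
\]
Schur's test, with $j>|s|$, bounds $L^sq^wL^{-s-\kappa}$. This proves
Proposition \ref{pro1} and closes the induction.
\end{proof}

\section{Riesz transforms and the SAK principle}

\begin{lemma}\label{lem8}
A subelliptic operator $L$ is essentially self-adjoint on
$H^\infty=\bigcap_sH^s$, and $H^\infty$ is the intersection of the domains
of its powers.
\end{lemma}

\begin{proof}
Suppose $u,Lu\in H^s$, and let $\Theta=\la D\ra^s\la tD\ra^{-2}$ with
$0<t\le1$. The first order term of $\Theta L\Theta^{-1}-L$ is imaginary. So
the self-adjoint part of $\Theta L\Theta^{-1}$ is $L+O(1)$, uniformly in $t$.
Hence
\[
c\|\Theta u\|_{H^\eps}^2\le\|\Theta Lu\|\,\|\Theta u\|+C\|\Theta u\|^2 .
\]
Letting $t\to0$ we get $u\in H^{s+\eps}$. By iteration, $u\in H^\infty$ if
$L^ku\in L^2$ for all $k\ge0$. In particular $(L+1)u=0$ has no nonzero
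solution in $L^2$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\lambda_0$ be large. Choose points $(x_\mu,\xi_\mu)$ with
$\lambda_\mu=|\xi_\mu|\ge\lambda_0$, and put
\[
O_\mu(t)=\big\{|x-x_\mu|^2+\lambda_\mu^{-2}|\xi-\xi_\mu|^2<t^2\big\}.
\]
We arrange that the sets $O_\mu(\frac18)$ cover $\{|\xi|\ge\lambda_0\}$ and
that the sets $O_\mu(\frac12)$ have bounded overlap. A translation and a
symplectic dilation turn $O_\mu(t)$ into $B(tR_\mu)$, where
$R_\mu=\sqrt{\lambda_\mu}$. Proposition \ref{pro1} will always be applied in
these coordinates.

Take real symbols $\psi_\mu,\psi_\mu'$, bounded in $S^0$, with
$\psi_\mu^2+\psi_\mu'^2=1$, such that $\psi_\mu$ equals one on
$O_\mu(\frac13)$ and is supported in $O_\mu(\frac12)$. Put
$p_\mu=\psi_\mu^2p+\psi_\mu'^2\lambda_\mu^2$ and $L_\mu=p_\mu^w$. Then
\[
L_\mu=\psi_\mu^wL\psi_\mu^w+\lambda_\mu^2(\psi_\mu'^w)^2+O(1)
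\ge c\lambda_\mu^{2\eps}-C\ge R_\mu^\eps .
\]
Let $\mathbf L=\bigoplus L_\mu$. We denote by $\mathcal D^s$ and
$\mathcal E^s$ the Hilbert scales with norms $\|L^s\cdot\|$ and
$\|\mathbf L^s\cdot\|$.

By a cutoff family we mean a family $\chi=(\chi_\mu)$ of real symbols,
bounded in $S^0$ and supported in $O_\mu(t)$ for a fixed $t<\frac13$. We
write $\chi\prec\chi'$ if $\chi_\mu'=1$ on $O_\mu(t')$ for some fixed $t'>t$.
Put $A_\chi u=(\chi_\mu^wu)_\mu$ and $M_\chi=\bigoplus\chi_\mu^w$. We first
show that
\begin{equation}\label{loc}
A_\chi:\mathcal D^s\to\mathcal E^s\quad\text{and}\quad
A_\chi^*:\mathcal E^s\to\mathcal D^s\quad\text{are bounded for all }s .
\end{equation}
By duality and interpolation it suffices to treat both operators for integers
$s=k\ge0$. The family $(\lambda_\mu^{2k}\chi_\mu)$ is an $\ell^2$-valued
symbol in $S^{2k}$. The diagonal matrix $(\lambda_\mu^{-2}p_\mu)$ is an
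operator valued symbol in $S^0$, and $p_\mu=p$ on $O_\mu(\frac13)$. So for
$\chi\prec\chi'$ the calculus gives, modulo operators with symbols in
$S^{-\infty}$,
\begin{equation}\label{two}
L^kA_\chi^*\equiv A_{\chi'}^*\mathbf L^kM_\chi,\qquad
\mathbf L^kA_\chi\equiv A_\chi L^k+[\mathbf L^k,M_\chi]A_{\chi'} .
\end{equation}
By Proposition \ref{pro1} with $\kappa=0$, $M_\chi$ is bounded on
$\mathcal E^k$. This proves \eqref{loc} for $A_\chi^*$.

The self-adjoint operator $T_\mu=i[L_\mu,\chi_\mu^w]$ equals
$\{p_\mu,\chi_\mu\}^w+O(1)$. Since $p_\mu\ge0$, we have
$\{p_\mu,\chi_\mu\}^2\ls p_\mu$. Lemma \ref{lem1} gives $T_\mu^2\le CL_\mu$,
and therefore $\pm T_\mu\le CL_\mu^{1/2}$. Proposition \ref{pro1} with
$\kappa=\frac12$ yields
\[
\big\|[L_\mu^k,\chi_\mu^w]w\big\|\ls\|L_\mu^{k-1/2}w\|
\le R_\mu^{-\eps/2}\|L_\mu^kw\| .
\]
For $u\in H^\infty$ put
$I_j(\chi)=\sum_\mu R_\mu^{-j\eps}\|L_\mu^k\chi_\mu^wu\|^2$. The second
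relation in \eqref{two} gives $I_j(\chi)\ls\|L^ku\|^2+I_{j+1}(\chi')$. If
$j\eps\ge8k$, then $I_j\ls\|u\|^2$ for every cutoff family, because
$\|L_\mu\|\ls R_\mu^4$. Finitely many iterations give
$I_0(\chi)\ls\|L^ku\|^2$. This proves \eqref{loc}.

Now take $\chi\prec\chi'\prec\chi''$ with $\sum\chi_\mu=1$ for large $|\xi|$,
and put $Q_\mu=\chi_\mu^wq^w\chi_\mu'^w$. Then
\[
q^w\equiv A_{\chi''}^*\Big(\bigoplus Q_\mu\Big)A_{\chi''} .
\]
The error has a symbol in $S^{-\infty}$, so it maps any $\mathcal D^s$ into
any $\mathcal D^t$. By \eqref{loc} and the hypothesis,
$\|L_\mu^{-\kappa/2}Q_\mu L_\mu^{-\kappa/2}\|\le C$. In the rescaled
coordinates the symbol of $Q_\mu$ belongs to $R_\mu^{2m}S_{R_\mu}$ and is
$O(R_\mu^{-\infty})$ outside $B(R_\mu)$. Proposition \ref{pro1} shows that
$\bigoplus Q_\mu$ maps $\mathcal E^{s+\kappa}$ boundedly into
$\mathcal E^s$. Another use of \eqref{loc} completes the proof.
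\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume $\eps\le1$. By Lemma \ref{lem1}, $L=p^w+C_0\la D\ra^\eps$ is
subelliptic when $C_0$ is large. The four symbols $p\pm\operatorname{Re}q$
and $p\pm\operatorname{Im}q$ are nonnegative. So the same lemma gives
$|\la q^wu,u\ra|\ls\la Lu,u\ra$. Theorem \ref{thm2} yields
$\|q^wu\|\ls\|Lu\|$, which is the case $s=0$.

Positivity of these four symbols also gives
$|\partial_xp|+|\partial_xq|\ls\la\xi\ra\sqrt p$. Hence conjugation by
$\la D\ra^s$ changes $p^w$ and $q^w$ by operators $f^w+O(1)$, where
$f\in S^1$ and $|f|^2\ls p$. By Lemma \ref{lem1}, applied to the real and
imaginary parts of $f$,
\[
\|f^wv\|^2\le C\la p^wv,v\ra+C\|v\|^2\le\tfrac14\|p^wv\|^2+C\|v\|^2 .
\]
The general case now follows from the case $s=0$ applied to $v=\la D\ra^su$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
In (i) we may assume that the $f_j$ are real. Then
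$(f_j^w)^2=(f_j^2)^w+O(1)\le CL$, so $\pm f_j^w\le CL^{1/2}$. By Theorem
\ref{thm2}, $f_j^w$ maps $\mathcal D^{s+1/2}$ into $\mathcal D^s$ for every
$s$, and (i) follows by composition. In (ii), Lemma \ref{lem1} gives
$0\le L_1\le CL$. So $L_1$ maps $\mathcal D^{s+1}$ into $\mathcal D^s$ for
every $s$. This proves (ii) for integers, and interpolation gives the rest.
\end{proof}

We finish this section with the two counterexamples.

\begin{remark}\label{rem1}
Theorem \ref{thm1} is false for $\eps=0$. The reason is the familiar failure
of separation for potentials with narrow spikes. On $\R^2$ take
$p=\xi_1^2+V(x_1)\xi_2^2$ and $q=\xi_1^2$. By Plancherel's theorem in $x_2$,
the estimate with $s=\eps=0$ would give
\begin{equation}\label{sep}
\|v''\|\le C\big(\|-v''+\lambda^2Vv\|+\|v\|\big),\qquad
v\in C_c^\infty(\R),\ \lambda>0 .
\end{equation}
For $j\ge2$ choose disjoint intervals $(t_j-l_j,t_j+l_j)\subset(0,1)$. Define
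$w_j$ by
\[
w_j(t_j)=1,\qquad w_j'(t_j)=0,\qquad
w_j''(t)=j\,l_j^{-2}\,\omega\big(j(t-t_j)/l_j\big).
\]
On the $j$th interval, $1\le w_j\le2$ and $|w_j'|\le1/l_j$. The potential
$V=\sum\lambda_j^{-2}w_j''/w_j$ is nonnegative, and it belongs to
$C_c^\infty$ if $\lambda_j$ grows fast enough. Take $\lambda=\lambda_j$ and
$v=w_j\,\omega((t-t_j)/l_j)$. The left side of \eqref{sep} is at least
$cj^{1/2}l_j^{-3/2}$, while the right side is $O(l_j^{-3/2})$.
\end{remark}

\begin{remark}\label{rem2}
Theorem \ref{thm3}(i) fails on every $L^r$ with $r\ne2$, already for $k=1$.
On $\R^3$ let
\[
f=(\xi_1^2-\xi_2^2-\xi_3^2)/\la\xi\ra,\qquad p=f^2+\la\xi\ra .
\]
Then $f^wL^{-1/2}$ is the Fourier multiplier $f/\sqrt p$. Its dilates
converge boundedly and almost everywhere to
$\operatorname{sgn}(\xi_1^2-\xi_2^2-\xi_3^2)$. If it were bounded on $L^r$,
so would be this limit, and so would be its restriction to almost every plane
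$\xi_1=\mathrm{const}$. Then the characteristic function of a disc would be a
multiplier of $L^r(\R^2)$, contrary to \cite{F0}.
\end{remark}

\section{Schr\"odinger operators on stratified groups}

Let $G$ be a stratified group, for instance a Heisenberg group, identified
with $\R^n$ by exponential coordinates. Let $X_1,\dots,X_d$ be a basis of the
first layer and $\Delta_G=\sum X_j^2$. The second order estimates for
Schr\"odinger operators on $G$ hold locally for potentials that depend on the
frequency and have the same order as $\Delta_G$. No reverse H\"older
condition is required.

\begin{theorem}\label{thm4}
Let $0\le V\in S^2$ and $L=-\Delta_G+V^w$. For every bounded open set
$\Omega\subset G$,
\[
\sum_{i,j}\|X_iX_ju\|+\|V^wu\|\le C\big(\|Lu\|+\|u\|\big),
\qquad u\in C_c^\infty(\Omega).
\]
\end{theorem}

\begin{proof}
Let $f_j\in S^1$ be the symbol of $-iX_j$, multiplied by a cutoff in $x$ that
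equals one near $\overline\Omega$. The fields are divergence free, so
$X_j=if_j^w$ on $C_c^\infty(\Omega)$. Put $p=\sum f_j^2+V$. Then
$\|p^wu-Lu\|\ls\|u\|$. Apply Theorem \ref{thm1} with $q=V$, and Theorem
\ref{thm3}(i) with $p+C_0\la\xi\ra^\eps$ in place of $p$. The left side of
the assertion is thus at most $C(\|Lu\|+\|u\|_{H^\eps})$. For small $\eps$,
H\"ormander's estimate \cite{H0} and Lemma \ref{lem1} give
\[
\|u\|_{H^\eps}^2\ls\sum_j\|X_ju\|^2+\|u\|^2\le\la Lu,u\ra+C\|u\|^2 ,
\]
and the theorem follows.
\end{proof}

\end{document}
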